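\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Discreteness of representations of cusped surface groups\\ in PU(2,1) is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HdC}{\mathbf H^{2}_{\mathbb C}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\bq}{\mathbf q}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\dev}{\mathrm{dev}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theo}{Theorem}
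\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a cusped surface of sufficiently negative Euler characteristic. We prove that no algorithm decides whether a representation of $\pi_1(\Sigma)$ in PU(2,1), given by matrices with entries in $\Q(i)$, is discrete, or whether it is discrete and faithful. We also prove that freeness of finitely generated subgroups, and membership in such subgroups, are undecidable in the Picard modular group $\SU(2,1;\Z[i])$. The groups involved are holonomy groups of complexes of real ideal triangles bent at right angles. In these complexes, the triangles around a vertex follow an orbit of a map of Collatz type.
\end{abstract}

{\small Key words: Complex hyperbolic geometry, representations of surface groups, discreteness, Picard modular group, decision problems.}

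{\small AMS classification 22E40, 20F10, 51M10, 03D35}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be an oriented surface of finite type with $\chi(\Sigma)<0$. Among the representations of $\pi_1(\Sigma)$ in a Lie group $G$, one wants to recognise those that are discrete and faithful. When $G={\rm PSL}(2,\R)$ and $\Sigma$ is closed, the Euler number does this. When $G={\rm PU}(2,1)$, the group of holomorphic isometries of the complex hyperbolic plane $\HdC$, the Toledo invariant separates the components of the representation variety of a closed surface \cite{Xia}. However, discrete and faithful representations occur in many of these components \cite{GKL,Bro}, and they do not in general fill them.

Discreteness in PU(2,1) has therefore been studied one family at a time. It is completely understood for ideal triangle groups, by Schwartz's theorem \cite{Sch} (see \cite{GoPr} for a recent proof). For other triangle groups and for quasi-Fuchsian groups we refer to \cite{LP,PP} and the references there. For cusped surfaces, March\'e and Will \cite{MW} gave coordinates on an open set that contains all discrete and faithful representations. Will \cite{Wi} then found a large discrete family, by bending along ideal triangulations through an angle of at most $\pi/2$. He pointed out that recognising the discrete representations in general remained inaccessible.

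In this paper we show that a general criterion cannot exist, if a criterion means something that can be carried out. Algorithms are understood in the sense of Turing. Their input consists of matrices with entries in $\Q(i)$, so it is exact and finite. A sequence of representations is \textit{computable} if an algorithm produces, from $k$, the images of a fixed generating set under the $k$-th representation.

\begin{theo}[\textbf{Undecidability Theorem}]\label{main}
There is an integer $r$ with the following property. For every surface $\Sigma$ with at least one puncture and $\chi(\Sigma)\leq -r$, there is a computable sequence of representations
$$\rho_k:\pi_1(\Sigma)\longrightarrow \SU(2,1;\Z[i,1/2])\subset{\rm PU}(2,1)$$
such that
\begin{enumerate}
\item each $\rho_k$ is either discrete and faithful, or neither discrete nor faithful;
\item no algorithm decides from $k$ which of the two cases occurs.
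\end{enumerate}
\end{theo}

The difficulty does not disappear when discreteness is known in advance. Let $\Gamma=\SU(2,1;\Z[i])$ be the Picard modular group over the Gaussian integers, which is a lattice (see \cite{FFP} for its geometry).

\begin{theo}[\textbf{Freeness Theorem}]\label{free}
There are matrices $h_1,\dots,h_r\in\Gamma$, freely generating a subgroup $H$, such that none of the following questions can be decided by an algorithm.
\begin{enumerate}
\item Given a point of $\partial\HdC$ with coordinates in $\Z[i]$, is it fixed by a non-trivial element of $H$?
\item Given a unipotent $g\in\Gamma$, is $\la h_1,\dots,h_r,g\ra$ a free group? Do $h_1,\dots,h_r,g$ generate it freely?
\item Given two unipotents $g,g'\in\Gamma$, does $g'$ belong to $\la h_1,\dots,h_r,g\ra$?
\end{enumerate}
\end{theo}

In particular, freeness of finitely generated subgroups is undecidable in ${\rm SL}(3,\Z[i])$, and hence in ${\rm SL}(6,\Z)$.

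Let us compare these statements with earlier work. In ${\rm PSL}(2,\R)$, Gilman and Maskit \cite{GM} gave a discreteness algorithm for two-generator groups. For any number of generators, one can search simultaneously for a fundamental polygon and for a violation of J\o rgensen's inequality; see \cite{Ka1,Ka2}. The closest result to Theorem \ref{main} is due to Kapovich \cite{Ka1}, who proved that discreteness in ${\rm PSL}(2,\C)$ is undecidable in the Blum--Shub--Smale model. In that model the inputs are arbitrary complex numbers, and the obstruction is that the discreteness locus is not a countable union of semi-algebraic sets. His theorem leaves open the case of algebraic entries.

On the algebraic side, freeness is undecidable for \textit{semigroups} of $3\times3$ integer matrices \cite{KBS}. As far as we know, the question was open for matrix groups. Membership is undecidable in ${\rm SL}(4,\Z)$, which contains a product of two non-abelian free groups \cite{Mi}, and in certain hyperbolic groups \cite{Rips}. It is decidable in 3-manifold groups \cite{FW}, and hence in the Bianchi groups, of which $\Gamma$ is the complex hyperbolic analogue.

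The proof has three main steps.

\begin{enumerate}
\item We extend the bending construction of \cite{Wi} from surfaces to 2-complexes. Up to four real ideal triangles may share an edge, with no shear and at right angles. Under a local condition, the holonomy of such a complex is faithful (Theorem \ref{embed}).
\item We exhibit a complex with 18 triangles that has many infinite cyclic covers with finitely generated free fundamental group. Such a cover contains a family of edges $(e_n)_{n\in\Z}$. One end of $e_n$ determines $n$ modulo $p$ and the other determines $n$ modulo $q$, where $p$ and $q$ are arbitrary positive even integers (Proposition \ref{piece}).
\item We join finitely many of these covers at their cusps and attach one more triangle to each $e_n$. The fundamental group remains free of finite rank. The new triangles are arranged around new vertices, along the orbits of any prescribed piecewise affine permutation (Theorem \ref{simul}).
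\end{enumerate}

A new vertex is then a parabolic fixed point exactly when the corresponding orbit is finite. By a theorem of Conway \cite{Con1,Con2}, this is undecidable for a suitable permutation. Adding one generator that fixes the vertex turns this into a question about discreteness or freeness.

Several of the ideas come from elsewhere. Step 1 is a peak reduction argument in the manner of Whitehead, and the local condition is close to convexity in systolic complexes \cite{JS}. Step 2 is a variant of the fibering criteria of Brown \cite{Br} and Bestvina and Brady \cite{BB}. Amalgams of fibre subgroups were used by Kapovich and Potyagailo \cite{KP} to construct wild Kleinian groups. The change of scale that occurs when fibres are matched along cusps is the spirality of \cite{RW,Sun}. To make Conway's maps bijective we use the tree traversal of \cite{LMT}.

The paper is arranged as follows. Section \ref{space} fixes notation and contains the one geometric estimate we need. Sections \ref{complexes}, \ref{fibred} and \ref{simulation} carry out the three steps above. Theorems \ref{main} and \ref{free} are proved in section \ref{proofs}. Section \ref{remarks} lists some consequences and the cases that remain open.

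\section{The complex hyperbolic 2-space}\label{space}

General references for this section are \cite{Go,Ka3}.

\subsection{Coordinates and isometries}

We equip $\C^3$ with the Hermitian form $\la U,W\ra=U_1\bar W_3+U_2\bar W_2+U_3\bar W_1$. A point $q\in\HdC$ has horospherical coordinates $(z,t,u)\in\C\times\R\times\R_{>0}$, and we lift it to
$$\bq=\begin{bmatrix}-w\\(1+i)z\\1\end{bmatrix},\qquad w=|z|^2+u-it.$$
The factor $1+i$ replaces the usual $\sqrt2$ so that our matrices are integral. The boundary consists of the points with $u=0$ and the point $\infty$, whose lift is $\be=[1,0,0]^T$. The Heisenberg translations are the matrices
$$[\zeta,\tau]=\begin{bmatrix}1&-(1-i)\bar\zeta&-|\zeta|^2+i\tau\\0&1&(1+i)\zeta\\0&0&1\end{bmatrix},\qquad
[\zeta,\tau][\zeta',\tau']=[\zeta+\zeta',\tau+\tau'+2\Im(\zeta\bar\zeta')].$$
The group $\SU(2,1;\Q(i))$ contains no non-trivial scalar, so we regard it as a subgroup of PU(2,1). We will use the following elements of $\Gamma$:
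$$X=[1,0],\qquad Y=[i,0],\qquad V=[0,4],\qquad I=-\begin{bmatrix}0&0&1\\0&1&0\\1&0&0\end{bmatrix}.$$
An element of SU(2,1) with trace zero has characteristic polynomial $\lambda^3-1$. Therefore
\begin{equation}\label{rel}
I^2=(XI)^3=(YI)^3=1 .
\end{equation}
Let $N=\la X,Y\ra$. We have $YX=XYV$, and $V$ is central in $N$. Every element of $N$ can be written uniquely as
$$(k,l,m):=V^mY^lX^k=[k+il,\,4m+2kl],\qquad k,l,m\in\Z .$$
In these coordinates,
\begin{equation}\label{moves}
(k,l,m)X=(k+1,l,m),\qquad (k,l,m)Y=(k,l+1,m-k).
\end{equation}

\subsection{Isometric balls}

For $n\in N$, set
$$\cB_n=\{q\in\HdC:\ |\la\bq,nI\be\ra|\leq|\la\bq,\be\ra|\}=n\cB_1 .$$
If $n=[\zeta,\tau]$, the defining inequality reads
\begin{equation}\label{ball}
\bigl|w-2z\bar\zeta+|\zeta|^2+i\tau\bigr|=\bigl||z-\zeta|^2+u-i\bigl(t-\tau+2\Im(z\bar\zeta)\bigr)\bigr|\leq1 .
\end{equation}
For $u=0$, the left hand side is the square of the Cygan distance from $[\zeta,\tau]$ to $[z,t]$. This is the left-invariant metric defined by the gauge $(|\zeta|^4+\tau^2)^{1/4}$; the triangle inequality is proved in \cite{Cy}.

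\begin{lem}\label{balls}
Let $n\neq n'$ be elements of $N$, and let $q\in\cB_n\cap\cB_{n'}$. Then one of the following holds.
\begin{enumerate}
\item $n'$ is one of $nX^{\pm1}$, $nY^{\pm1}$.
\item There are $n''\in N$ and $\epsilon,\epsilon'\in\{\pm1\}$ such that $\{n,n'\}=\{n''X^\epsilon,n''Y^{\epsilon'}\}$, and $|\la\bq,n''I\be\ra|<|\la\bq,\be\ra|$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $u$ by $0$ strictly decreases the left hand side of (\ref{ball}). So $n$ and $n'$ are at Cygan distance less than $2$ from each other. Writing $n^{-1}n'=[\zeta,\tau]$, we get $|\zeta|^4+\tau^2<16$. If $\zeta=0$ or $|\zeta|=1$, then $\tau\in4\Z$, so $\tau=0$ and we are in the first case. Otherwise $|\zeta|^2=2$ and $\tau=\pm2$. These eight elements are the products $X^{\pm1}Y^{\pm1}$ and $Y^{\pm1}X^{\pm1}$, so $n''$ exists.

We may translate so that $n''=1$. By (\ref{ball}), the numbers
$$\alpha=w+1-2\epsilon z\qquad\text{and}\qquad\beta=w+1+2i\epsilon'z$$
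have modulus at most $1$. Now $\beta+i\epsilon\epsilon'\alpha=(1+i\epsilon\epsilon')(w+1)$, so $|w+1|^2\leq2$. Since $\Re w>0$, this gives $|w|^2\leq1-2\Re w<1$, which is the required inequality.
\end{proof}

\section{Complexes of real ideal triangles}\label{complexes}

\subsection{Definitions}

We view a subset $S\subset N$ as a labelled graph. There is an $x$-arrow from $n$ to $nX$, and a $y$-arrow from $n$ to $nY$, whenever both ends lie in $S$.

\begin{defi}
A non-empty subset $S\subset N$ is \textit{admissible} if its graph is connected and if $S$ contains $n$ whenever it contains both one of $nX^{\pm1}$ and one of $nY^{\pm1}$.
\end{defi}

The second condition is automatic when $SX=S$.

\begin{defi}\label{bent}
A \textit{bent complex} is a countable set $\cD$, whose elements are called \textit{darts}, with a fixed point free involution $\iota$ and two partially defined injections $x$ and $y$. These maps are written on the right and satisfy the following conditions.
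\begin{enumerate}
\item If $dx$ is defined, then $d(x\iota)^3$ is defined and equals $d$. The same holds for $y$.
\item Each connected component of the graph formed by the $x$-arrows and $y$-arrows is isomorphic, as a labelled graph, to $P\backslash S$. Here $S\subset N$ is admissible, and $P$ is a subgroup of $N$ that preserves $S$ under left multiplication.
\end{enumerate}
The components in condition 2 are the \textit{vertices} of $\cD$. The pairs $\{d,d\iota\}$ are its \textit{edges}, and the cycles in condition 1 are its \textit{triangles}.
\end{defi}

Consider the graph whose nodes are the darts, with all the arrows and with one segment for each edge. A path in this graph has a \textit{label} in $\Gamma$, obtained by multiplying from left to right $X^{\pm1}$ for each $x$-arrow, $Y^{\pm1}$ for each $y$-arrow and $I$ for each edge.

We make this graph into a 2-complex $|\cD|$ by attaching two kinds of discs. There is one for each triangle. There is also one for each cyclically reduced closed path that stays in one vertex and has trivial label. A vertex together with its discs is called a \textit{link}. The link of a vertex $P\backslash S$ has fundamental group $P$, and the isomorphism is given by labels.

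Assume that $\cD$ is connected, and choose a base dart. By (\ref{rel}), labels define a homomorphism
$$\hol:\pi_1|\cD|\longrightarrow\Gamma .$$
They also define an equivariant map $\dev$ from the darts of the universal cover $\tilde\cD$ to $\Gamma$. As $\hol$ is injective on the fundamental group of each link, each vertex $v$ of $\tilde\cD$ is a copy of an admissible set $S$. On it, $\dev$ has the form $n\mapsto gn$ for some $g\in\Gamma$.

Since $N$ fixes $\be$, the null vector $\bv=\dev(d)\be$ does not depend on the dart $d\in v$. We say that two vertices are \textit{adjacent} if an edge joins them. The vertices adjacent to $v$ have vectors $gnI\be$, with $n\in S$. We set
\begin{equation}\label{region}
R_v=\{q:\ |\la\bq,\bv\ra|<|\la\bq,\bv'\ra|\text{ for all $v'$ adjacent to $v$}\}=g\Bigl(\HdC\setminus\bigcup_{n\in S}\cB_n\Bigr).
\end{equation}
This set is not empty, because it contains $gq$ whenever $q$ has height $u>1$.

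\begin{rem}
The three vertices of a triangle of $\tilde\cD$ are mapped to a translate of $(\infty,[0,0],[\zeta,0])$ with $\zeta^4=1$. This is a real ideal triangle. Two triangles with a common edge have invariant $1$ or $\pm i$ in the sense of \cite{Wi}. Thus there is no shear, and the bending angles are $0$ and $\pm\pi/2$. The latter are the extreme values allowed in the discreteness theorem of \cite{Wi}.
\end{rem}

\subsection{The embedding theorem}

\begin{theo}[\textbf{Embedding Theorem}]\label{embed}
Let $\cD$ be a connected bent complex.
\begin{enumerate}
\item If $v\neq v'$ are vertices of $\tilde\cD$ and $q\in R_v$, then $|\la\bq,\bv\ra|<|\la\bq,\bv'\ra|$. In particular, the sets $R_v$ are pairwise disjoint.
\item The homomorphism $\hol$ is injective.
\end{enumerate}
\end{theo}

\begin{proof}
1. Fix $q\in R_v$, and call $|\la\bq,\bv''\ra|$ the \textit{size} of a vertex $v''$. The null vectors whose product with $\bq$ is bounded by a given constant form a compact set, and our vectors lie in $\Z[i]^3$. Hence only finitely many sizes lie below any given bound.

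Suppose that the size of $v'$ is at most that of $v$. Among the sequences of adjacent vertices from $v$ to $v'$, consider those for which the maximal size is smallest. Among these, choose one in which the maximum occurs the least number of times. Since $q\in R_v$, the maximum exceeds the size of $v$. It is therefore attained at an interior term $v_0$.

Identify $v_0$ with an admissible set $S$, so that $\dev(n)=gn$. Let $n,n'\in S$ be darts leading to the previous term and to the next term. These two terms are not larger than $v_0$, so $g^{-1}q\in\cB_n\cap\cB_{n'}$. By Lemma \ref{balls} there are three cases.
\begin{itemize}
\item If $n=n'$, the two terms are equal. We delete $v_0$ and one of them.
\item If $n$ and $n'$ are joined by an arrow, the triangle containing this arrow shows that the two terms are adjacent. We delete $v_0$.
\item Otherwise, the element $n''$ of Lemma \ref{balls} lies in $S$ by admissibility. It leads to a vertex $v_1$ that is strictly smaller than $v_0$. The triangles containing the arrows between $n''$ and $n$, $n'$ show that $v_1$ is adjacent to both terms. We replace $v_0$ by $v_1$.
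\end{itemize}
Each case contradicts the choice of the sequence.

2. We have $R_{\gamma v}=\hol(\gamma)R_v$. If $\hol(\gamma)=1$, then $\gamma$ fixes $v$ by part 1. So $\gamma$ is conjugate into the fundamental group of a link, on which $\hol$ is injective.
\end{proof}

\section{A fibred complex}\label{fibred}

\subsection{Cyclic covers and matchings}

Let $\cD$ be a finite bent complex in which every triangle has three distinct edges, its \textit{sides}. A \textit{weight} is an integer valued function $\omega$ on the arrows whose algebraic sum along the boundary of each 2-cell of $|\cD|$ is zero. Edges contribute zero to these sums.

A weight defines a bent complex $\cD^\omega=\cD\times\Z$, which need not be connected. The map $\iota$ preserves the second coordinate, called the \textit{level}, and each arrow adds its weight to the level. Each vertex of $\cD^\omega$ above $P\backslash S$ is a copy of $P'\backslash S$, where $P'$ is the kernel of the homomorphism $P\to\Z$ induced by $\omega$.

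A \textit{matching} is a bijection from the triangles of $\cD$ to its edges that sends each triangle to one of its sides. Choose a lift to $\cD^\omega$ of each triangle. The \textit{value} of a matching is the sum, over these lifts, of the levels of the matched sides. A different choice of lifts changes all values by the same constant.

An \textit{expansion} adds to a 2-complex one new edge and one new triangle that has this edge as a side exactly once. The inverse operation is a \textit{collapse}. Neither changes the fundamental group.

\begin{lem}\label{collapse}
Assume that there is exactly one matching of maximal value and exactly one of minimal value. Then $|\cD^\omega|$ is obtained from the union of its links and finitely many edges by a finite or infinite sequence of expansions.
\end{lem}

\begin{proof}
Take the maximal matching. For each edge $e$ of $\cD$, and each other side $e'$ of the triangle matched with $e$, draw an arc from $e$ to $e'$. Its length $\ell(e,e')$ is the level of $e'$ minus the level of $e$ in a lift of that triangle.

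Shifting the matching along a simple directed cycle gives another matching, and changes the value by the length of the cycle. So all directed cycles have negative length. This remains true if we add a small $\epsilon>0$ to all lengths. Let $o(e)$ be the maximal modified length of a directed walk starting at $e$. Then
$$\ell(e,e')+o(e')-o(e)<0 .$$
Give the edge of level $n$ above $e$ the height $h=n+o(e)$. Every triangle of $\cD^\omega$ now has a unique highest side, and every edge is the highest side of exactly one triangle. In the same way, the minimal matching gives a height $h'$ that has these two properties for lowest sides. The difference $h-h'$ is bounded, and so are the differences of level within a triangle.

For large $R$, let $Z$ consist of all the links, the edges with $h\leq R$ and $h'\geq-R$, and the triangles all of whose sides are such edges. It has finitely many edges and triangles. Add the edges with $h>R$ in increasing order of $h$, each together with the triangle of which it is the highest side. Each step is an expansion. Treating the edges with $h'<-R$ symmetrically, we obtain all of $|\cD^\omega|$.

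Finally, take a triangle of $Z$ whose highest side is as high as possible. That side lies on no other triangle of $Z$, so we can collapse it. Repeating this removes all the triangles of $Z$.
\end{proof}

\subsection{The complex $\cD_0$}

The complex $\cD_0$ has 36 darts. For each $j\in\Z/3\Z$, they are
$$AB_j,\ AC_j,\ BA_j,\ BC_j,\ CA_j,\ CB_j,\qquad ab_j,\ ac_j,\ ba_j,\ bc_j,\ ca_j,\ cb_j .$$
The involution $\iota$ reverses the two letters, and we name an edge after its dart in alphabetical order. Two darts with the same first letter and the same index form a \textit{row}. The rows are denoted by $A_j,B_j,C_j,a_j,b_j,c_j$. The map $x$ exchanges the two darts of each row. The map $y$ is defined on 18 darts:
$$\begin{array}{lll}
AB_j\mapsto BA_{j+1},\qquad & BC_j\mapsto CB_{j+1},\qquad & ac_j\mapsto ca_{j+1},\\[2pt]
AC_j\mapsto ba_{j+1}, & ab_j\mapsto cb_{j+1}, & bc_j\mapsto CA_{j+1}.
\end{array}$$

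Condition 1 of Definition \ref{bent} is immediate. The three edges $AB_j,AC_j,BC_j$ are the sides of two $x$-triangles, which form a thrice punctured sphere $\Pi_j$. Likewise $ab_j,ac_j,bc_j$ are the sides of two $x$-triangles forming a sphere $\pi_j$. Each edge is also a side of exactly one of the six $y$-triangles
$$\begin{array}{c}
U_{AB}=\{AB_0,AB_1,AB_2\},\qquad U_{BC}=\{BC_0,BC_1,BC_2\},\qquad U_{ac}=\{ac_0,ac_1,ac_2\},\\[3pt]
U_j=\{AC_j,ab_{j+1},bc_{j+2}\}\quad (j\in\Z/3\Z).
\end{array}$$

To check condition 2, consider the sets
\begin{align*}
S_1&=\{l=0,\ m\text{ even}\}\cup\{l=1\}\cup\{l=2,\ m\text{ odd}\},\\
S_2&=\{l=0\}\cup\{l=1\}.
\end{align*}
They are connected by (\ref{moves}) and invariant under right multiplication by $X$, so they are admissible. Since $X^2(k,l,m)=(k+2,l,m-2l)$, the group $P_1=\la X^2,V^2\ra$ preserves $S_1$ and the group $P_2=\la X^2,V\ra$ preserves $S_2$.

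The complex $\cD_0$ has six vertices. The vertex $v_j$ is made of the rows $A_j$, $B_{j+1}$, $b_{j+1}$ and $C_{j+2}$. By (\ref{moves}) it is isomorphic to $P_1\backslash S_1$, through the following table, in which $k$ and $m$ are read modulo 2.
$$\begin{array}{cccccccc}
AB_j&AC_j&BA_{j+1}&BC_{j+1}&bc_{j+1}&ba_{j+1}&CA_{j+2}&CB_{j+2}\\[2pt]
(0,0,0)&(1,0,0)&(0,1,0)&(1,1,0)&(0,1,1)&(1,1,1)&(0,2,1)&(1,2,1)
\end{array}$$
The vertex $w_j$ is made of the rows $a_j$ and $c_{j+1}$. It is isomorphic to $P_2\backslash S_2$: the darts $ab_j$, $ac_j$, $cb_{j+1}$, $ca_{j+1}$ correspond to $(k,l)=(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$, with $k$ read modulo 2. Thus $\cD_0$ is a bent complex.

\subsection{The weights}

Let $p$ and $q$ be positive even integers. Put
$$s_0=p/2,\qquad s_1=q/2,\qquad s_2=-(p+q)/2,$$
and choose integers $M\gg K\gg p+q$. We assign a \textit{speed} to each row as follows.
\begin{itemize}
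\item The four rows of $v_j$ have speed $s_j$.
\item For $j=0,1,2$, the row $a_j$ has speed $(j+1)K$, and the row $c_j$ has speed $-(j+1)K-s_{j-1}$.
\end{itemize}
The weight $\omega$ of an $x$-arrow is the speed of its row. The $y$-arrows starting at $AB_0$ and $BC_0$ have weight $-M$, those starting at $AB_2$ and $BC_1$ have weight $M$, and the others have weight $0$.

\begin{lem}\label{weight}
The function $\omega$ is a weight. On the group $P_1$ of $v_j$ it takes the values $\omega(X^2)=2s_j$ and $\omega(V^2)=0$. It is non-zero on the group $P_2$ of $w_j$.
\end{lem}

\begin{proof}
The speeds of the three rows of $\Pi_j$ are $s_j$, $s_{j-1}$, $s_{j-2}$. Those of $\pi_j$ are $(j+1)K$, $s_{j-1}$, $-(j+1)K-s_{j-1}$. Both triples have sum zero, so $\omega$ vanishes on the $x$-triangles. It clearly vanishes on the $y$-triangles.

In $v_j$, the $y$-arrows entering and leaving the row $B_{j+1}$ have opposite weights, and the other two have weight zero. So the weight of a closed path is $s_j$ times the coordinate $k$ of its label. This proves the assertions about $v_j$.

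In $w_j$, the $y$-arrows have weight zero. Suppose that a closed path based in $a_j$ makes, algebraically, $n_0$ steps along $a_j$ and $n_1$ steps along $c_{j+1}$. Its label is $X^{n_0+n_1}V^{n_1}$. If this is trivial, then $n_0=n_1=0$ and the weight vanishes. Finally, the loop around the row $a_j$ has weight $2(j+1)K\neq0$.
\end{proof}

\begin{lem}\label{unique}
For the weight $\omega$, there is exactly one matching of maximal value and exactly one of minimal value.
\end{lem}

\begin{proof}
In any matching, the two triangles of a sphere use two of its three edges. The third edge is matched with its $y$-triangle. So a matching consists of a bijection between the six spheres and the six $y$-triangles that pairs each sphere with a neighbouring triangle, together with a binary choice in each sphere.

Suppose that the rows $A,B,C$ of a sphere have speeds $\alpha,\beta,\gamma$. We can lift its two triangles so that the sides $(AB,AC,BC)$ have levels $(0,\alpha,-\beta)$ and $(0,-\alpha,\beta)$. If the third edge is $BC$, $AC$ or $AB$, the sphere contributes $\pm\alpha$, $\pm\beta$ or $\pm\gamma$ respectively to the value. The sign is the binary choice. No speed is zero, so in an extremal matching all the signs are forced.

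We can lift the $y$-triangles so that all their sides have level $0$, except $AB_0$ at level $M$ and $BC_1$ at level $-M$. The triangles $U_{AB}$ and $U_{BC}$ are matched with edges $AB_j$ and $BC_{j'}$, where $j\neq j'$. They contribute $M$ if $(j,j')=(0,2)$, $-M$ if $(j,j')=(2,1)$, and $0$ otherwise. Since $M\gg K$, the pair $(j,j')$ is forced in an extremal matching. The remaining sphere $\Pi_{j''}$ is then paired with $U_{j''}$.

It remains to pair the spheres $\pi_0,\pi_1,\pi_2$ with $U_{ac}$ and the other two triangles $U_j$. The adjacency graph of the three $\pi_j$ and the three $U_j$ is a hexagon. Once $U_{j''}$ and the sphere $\pi_n$ paired with $U_{ac}$ are removed from it, there is exactly one way to finish. The three spheres then contribute
$$\pm\Bigl(\sum_{j\neq n}(j+1)K+O(p+q)\Bigr)=\pm\bigl((5-n)K+O(p+q)\bigr),$$
with the plus sign for the maximum and the minus sign for the minimum. Since $K\gg p+q$, we must have $n=0$ in both cases.
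\end{proof}

We call $\cP(p,q)=\cD_0^\omega$ a \textit{piece}. Its \textit{marked edges} $e_n$, for $n\in\Z$, are those above $AC_0$. The darts of $e_n$ are
$$e_n^-=(AC_0,n)\qquad\text{and}\qquad e_n^+=(CA_0,n).$$
The vertices above $v_0$ are the \textit{entrances} of the piece, and those above $v_1$ are its \textit{exits}.

\begin{prop}\label{piece}
The piece $\cP(p,q)$ has the following properties.
\begin{enumerate}
\item It has finitely many vertices, and each link has fundamental group $\Z$. It is obtained from its links and finitely many edges by expansions.
\item Two darts $e_n^-$ and $e_{n'}^-$ lie in the same entrance if and only if $n\equiv n'$ modulo $p$. For each $n$, this entrance can be identified with $\la V^2\ra\backslash S_1$ so that $e^-_{n+pk}=(2k+1,0,0)$ for all $k$.
\item Two darts $e_n^+$ and $e_{n'}^+$ lie in the same exit if and only if $n\equiv n'$ modulo $q$. For each $n$, this exit can be identified with $\la V^2\ra\backslash S_1$ so that $e^+_{n+qk}=(2k,2,1)$ for all $k$.
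\end{enumerate}
\end{prop}

\begin{proof}
Both $P_1$ and $P_2$ are isomorphic to $\Z^2$, and $\omega$ is non-zero on each of them. So part 1 follows from Lemmas \ref{collapse}, \ref{weight} and \ref{unique}. For parts 2 and 3, note that $AC_0\in v_0$ and $CA_0\in v_1$. The kernel of $\omega$ on $P_1$ is $\la V^2\ra$. Two steps along a row raise the level by $p$ above $v_0$, and by $q$ above $v_1$. The coordinates are read from the table.
\end{proof}

\section{The simulation theorem}\label{simulation}

\subsection{Piecewise affine permutations}

\begin{defi}
Let $\Omega$ be a finite set. A permutation $f$ of $\Omega\times\Z$ is \textit{piecewise affine} if $\Omega\times\Z$ is a finite disjoint union of arithmetic progressions, on each of which $f$ has the form
\begin{equation}\label{rule}
(\sigma,\,n+pk)\longmapsto(\sigma',\,n'+qk)\qquad(k\in\Z),
\end{equation}
for some positive integers $p$ and $q$.
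\end{defi}

We use the following theorem of Conway \cite{Con1,Con2}. Given a finite list of positive rationals $\lambda_1,\dots,\lambda_\kappa$ and an integer $n$, let $T(n)=\lambda_jn$, where $j$ is the first index for which this product is an integer. If there is no such index, $T(n)$ is undefined and we call $n$ \textit{terminal}. We say that $n$ \textit{halts} if its iterates under $T$ reach a terminal integer. \textit{For a suitable list, no algorithm decides whether a given positive integer halts.}

\begin{prop}\label{conway}
There are a piecewise affine permutation $f$ of a set $\Omega\times\Z$, two computable sequences $(\alpha_k)$ and $(\alpha_k')$ in $\Omega\times\Z$, and an undecidable set $E\subset\N$ such that
\begin{itemize}
\item if $k\in E$, then $\alpha_k$ and $\alpha_k'$ lie in the same orbit of $f$, and this orbit is finite;
\item if $k\notin E$, then $\alpha_k$ and $\alpha_k'$ lie in two distinct infinite orbits.
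\end{itemize}
\end{prop}

\begin{proof}
Start with Conway's list, and multiply every $\lambda_j$ by a prime $\ell$ that divides none of the numerators and denominators. This does not change which integers halt.

Consider the graph on $\Z$ with an edge from $n$ to $T(n)$ whenever $T(n)$ is defined. It is locally finite. On positive integers, $T$ raises the $\ell$-adic valuation by one, and at most one edge leaves each integer. So the component of a positive integer $n$ is a tree.

If $n$ halts at $n'$, every integer in this tree reaches $n'$, in a number of steps bounded by the valuation of $n'$. The tree is then finite and has exactly one terminal vertex. If $n$ does not halt, the tree is infinite and has no terminal vertex.

A half-edge at $n$ is described by the index $j$ of its edge and by whether the edge is incoming or outgoing. So the half-edges form a subset of $\Omega_0\times\Z$, where $\Omega_0=\{1,\dots,\kappa\}\times\{\text{in},\text{out}\}$. This subset is periodic in $n$. Fix an order on $\Omega_0$. Define $f_0$ on a half-edge by passing to the other half of the same edge, and then to the cyclically next half-edge at that vertex. Extend $f_0$ by the identity to the rest of $\Omega_0\times\Z$. On each residue class modulo a sufficiently divisible integer, $f_0$ acts on the second coordinate by multiplication by $1$, $\lambda_j$ or $\lambda_j^{-1}$, and its first coordinate is constant. Hence $f_0$ is a piecewise affine permutation.

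The map $f_0$ walks around each tree. A closed walk in a tree crosses each edge equally often in the two directions. So a finite orbit contains, with each half-edge, the opposite one, and therefore also the next one at the same vertex. It thus contains all the half-edges of the tree. Consequently, the half-edges of a finite tree form a single orbit, and those of an infinite tree lie in infinite orbits.

Now let $\Omega=\Omega_0\times\Z/2\Z$. Let $f$ act as $f_0$, and in addition change the coordinate in $\Z/2\Z$ whenever it arrives at the first half-edge of a terminal vertex. This is again a piecewise affine permutation. Let $\alpha_k$ and $\alpha_k'$ be the two copies of the outgoing half-edge of the $k$-th non-terminal positive integer. Let $E$ be the set of $k$ for which this integer halts. These data have the required properties.
\end{proof}

\subsection{Gluing the pieces}

\begin{theo}[\textbf{Simulation Theorem}]\label{simul}
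Let $f$ be a piecewise affine permutation of $\Omega\times\Z$. There are a bent complex $\cD$ and a dart $d(\alpha)$ for each $\alpha\in\Omega\times\Z$ with the following properties.
\begin{enumerate}
\item $\cD$ has finitely many connected components, and each has a finitely generated free fundamental group.
\item The darts $d(\alpha)$ and $d(\alpha')$ lie in the same vertex if and only if $\alpha$ and $\alpha'$ lie in the same orbit of $f$.
\item This vertex is isomorphic to $P\backslash\la Y\ra$ for a subgroup $P$ of $\la Y\ra$, and $P$ is non-trivial if and only if the orbit is finite.
\item The darts form a finite union of copies of $\Z$, on which $\iota$, $x$ and $y$ are computable. The map $\alpha\mapsto d(\alpha)$ is computable.
\end{enumerate}
\end{theo}

\begin{proof}
\noindent\textbf{Step 1: the pieces.} Let $L$ be a common multiple of the numbers $2p$ and $2q$ for all the rules (\ref{rule}) that define $f$. For each $\sigma\in\Omega$, take a piece $\cP(L,L)$, with marked edges $e^\sigma_n$. For each rule $\nu$, take a piece $\cP(L/p,L/q)$, with marked edges $e^\nu_k$. Define a permutation $F$ of the set of all marked edges by
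$$e^\sigma_{n+pk}\longmapsto e^\nu_k\longmapsto e^{\sigma'}_{n'+qk},$$
where $\nu$ is the rule (\ref{rule}). Then $F^2$ acts on the edges $e^\sigma_n$ as $f$ does.

Adding $L$ to $n+pk$ adds $L/p$ to $k$, and adding $L/q$ to $k$ adds $L$ to $n'+qk$. By Proposition \ref{piece}, $F$ therefore pairs the exits bijectively with the entrances. For each pair, we can choose coordinates so that
\begin{equation}\label{align}
e^+=(2k,2,1)\text{ in the exit}\quad\Longleftrightarrow\quad (Fe)^-=(2k+1,0,0)\text{ in the entrance.}
\end{equation}

\medskip
\noindent\textbf{Step 2: the new triangles.} For each marked edge $e$, add two darts $b_e$ and $d_e=b_e\iota$. Extend $y$ by
$$e^+y=b_e,\qquad b_ey=(Fe)^-,\qquad d_{Fe}\,y=d_e .$$
The map $y$ remains injective, because $CA_0$ had no image and $AC_0$ had no preimage. The new arrows form one new triangle for each $e$:
$$e^+\overset{y}{\longmapsto}b_e\overset{\iota}{\longmapsto}d_e\overset{y}{\longmapsto}d_{F^{-1}e}\overset{\iota}{\longmapsto}b_{F^{-1}e}\overset{y}{\longmapsto}e^-\overset{\iota}{\longmapsto}e^+ .$$
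So condition 1 of Definition \ref{bent} holds. Call the result $\cD$, and put $d(\sigma,n)=d_{e^\sigma_n}$.

\medskip
\noindent\textbf{Step 3: the vertices.} The darts $d_e$ form one vertex for each orbit of $F$. This vertex is a line or a circle of $y$-arrows, that is, a quotient of the admissible set $\la Y\ra$. This gives properties 2 and 3, and property 4 is clear.

The only other change is that each exit has been joined to its entrance through the darts $b_e$. Left multiplication by $VY^4X^{-1}$ sends $(k,l,m)$ to $(k-1,l+4,m+l+1)$. Let
$$S_3=S_1\ \cup\ \{l=3,\ k\text{ even},\ m\text{ odd}\}\ \cup\ VY^4X^{-1}S_1 .$$
The third part of $S_3$ is $\{l=4,\ m\text{ odd}\}\cup\{l=5\}\cup\{l=6,\ m\text{ even}\}$. The point $(2k+1,0,0)$ of $S_1$ has become $(2k,4,1)$ in it. By (\ref{moves}), the only arrows of $S_3$ that meet the middle part are, modulo $V^2$,
$$(2k,2,1)\overset{y}{\longmapsto}(2k,3,1)\overset{y}{\longmapsto}(2k,4,1).$$
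In view of (\ref{align}), the joined vertex is isomorphic to $\la V^2\ra\backslash S_3$.

The set $S_3$ is connected. Suppose that $n\notin S_3$ and that one of $nX^{\pm1}$ lies in $S_3$. Then $n=(k,3,m)$ with $k$ and $m$ odd. Hence $nY=(k,4,m-k)$ and $nY^{-1}=(k,2,m+k)$ have even last coordinate, and neither lies in $S_3$. So $S_3$ is admissible, and $\cD$ is a bent complex.

\medskip
\noindent\textbf{Step 4: the fundamental group.} The links formed by the darts $d_e$ contain no discs. Each of their arrows lies on exactly one triangle, a new one. Remove each new triangle together with this arrow. The edges $\{b_e,d_e\}$ then have a free end, and we remove them too. Neither operation changes the fundamental group.

What remains is the union of the pieces, except that each pair of links formed by an exit and its entrance now lies in one larger link, whose group is $\la V^2\ra$. The expansions of Proposition \ref{piece} involve only edges and triangles, so they are still expansions here. We are thus reduced to finitely many links, each with infinite cyclic fundamental group, joined by finitely many edges. Property 1 follows from van Kampen's theorem.
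\end{proof}

\section{The undecidability theorem}\label{proofs}

\subsection{The group $H$}

Apply Theorem \ref{simul} to the permutation of Proposition \ref{conway}. Choose a base dart in each of the finitely many components of $\cD$. Given any dart, an exhaustive search finds a path to it from one of the base darts. So we can compute the component that contains it.

If $k\in E$, the darts $d(\alpha_k)$ and $d(\alpha'_k)$ lie in the same component. Since $E$ is undecidable, there is one component for which membership in $E$ remains undecidable among those $k$ whose two darts both lie in it. We keep only this component and these values of $k$, which we renumber. The new set $E$ is still undecidable.

Let $H=\hol(\pi_1|\cD|)\subset\Gamma$. By Theorems \ref{embed} and \ref{simul}, $H$ is free of finite rank. Let $h_1,\dots,h_r$ be a basis.

For each $k$, we compute paths from the base dart to $d(\alpha_k)$ and to $d(\alpha'_k)$. Let $g_k,g_k'\in\Gamma$ be their labels. The lifts of these paths end in vertices $u_k$ and $u_k'$ of $\tilde\cD$. By (\ref{region}),
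$$R_{u_k}=g_k(\HdC\setminus\cT),\qquad R_{u'_k}=g'_k(\HdC\setminus\cT),\qquad\text{where }\ \cT=\bigcup_{n\in\Z}\cB_{Y^n}.$$

\begin{lem}\label{dichotomy}
\begin{enumerate}
\item If $k\in E$, then $g_kY^\ell g_k^{-1}\in H$ for some $\ell>0$, and $g_k'\in Hg_k\la Y\ra$.
\item If $k\notin E$, then the sets $hR_{u_k}$ and $h'R_{u_k'}$, for $h,h'\in H$, are pairwise disjoint. Moreover, no non-trivial element of $H$ fixes $g_k\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
If $k\in E$, the two darts lie on one circle of $y$-arrows, which gives part 1.

If $k\notin E$, the vertices $u_k$ and $u_k'$ have trivial stabilisers and lie in different orbits of the deck group. The disjointness then follows from Theorem \ref{embed}. Suppose that $h\in H$ fixes $g_k\infty$. Since $h$ and $h^{-1}$ are integral, $h$ multiplies the primitive vector $g_k\be$ by a unit. By part 1 of Theorem \ref{embed}, $h$ fixes $u_k$. Hence $h=1$.
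\end{proof}

\subsection{Adding a generator}

Let $\Delta={\rm diag}(2,1,1/2)\in\SU(2,1)$. It acts by $(z,t,u)\mapsto(2z,4t,4u)$. Put $\Lambda=V^3\Delta$.

\begin{lem}\label{pingpong}
Let $k\notin E$.
\begin{enumerate}
\item If $C$ is $V^2$ or $\Lambda$, then $h_1,\dots,h_r$ and $g_kCg_k^{-1}$ freely generate a discrete group.
\item The elements $h_1,\dots,h_r$, $g_kV^2g_k^{-1}$ and $g_k'V^2g_k'^{-1}$ freely generate a free group.
\end{enumerate}
\end{lem}

\begin{proof}
Write $z=\xi+i\eta$, and set $\varphi=t-2\xi\eta$. By (\ref{ball}), on $\cB_{Y^n}$ we have $\xi^2+(\eta-n)^2\leq1$ and $|t-2n\xi|\leq1$. Since $\varphi=(t-2n\xi)-2\xi(\eta-n)$, it follows that $|\varphi|\leq2$ on $\cT$.

Let $Z=\{-2\leq\varphi<4\}$ and $O=\{2<\varphi<4\}$. Then $\cT\subset Z$, and $O$ is a non-empty open subset of $Z\setminus\cT$. The map $V^2$ adds $8$ to $\varphi$. The map $\Lambda$ multiplies $\varphi+4$ by $4$, and $\varphi+4$ takes values in $[2,8)$ on $Z$. So in both cases
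\begin{equation}\label{shift}
C^nZ\cap Z=\emptyset\qquad\text{for all }n\neq0 .
\end{equation}

1. Conjugate so that $g_k=1$. By Lemma \ref{dichotomy}, every non-trivial element of $H$ maps the complement of $\cT$ into $\cT$. By (\ref{shift}), every non-trivial power of $C$ maps $Z$ into its complement. By induction on length, a non-trivial reduced word of $H*\la C\ra$ maps $O$ either into $\cT$ or into the complement of $Z$. In both cases the image is disjoint from $O$. So $H*\la C\ra$ embeds, and its image is discrete.

2. Let $R_0$ be the union of the sets $hR_{u_k}$ and $hR_{u_k'}$ for $h\in H\setminus\{1\}$. The three sets $R_0$, $R_{u_k}$ and $R_{u'_k}$ are disjoint. Non-trivial elements of $H$ map the last two into $R_0$. By (\ref{shift}), non-trivial powers of $g_kV^2g_k^{-1}$ map the complement of $R_{u_k}$ into $R_{u_k}$. The same holds for $g_k'$ and $R_{u_k'}$. The ping-pong lemma applies.
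\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{free}}

\begin{proof}[Proof of Theorem \ref{free}]
In each part we show that the answer determines whether $k\in E$.

1. By Lemma \ref{dichotomy}, the point $g_k\infty$ is fixed by a non-trivial element of $H$ if and only if $k\in E$.

2. Take $g=g_kV^2g_k^{-1}$. If $k\notin E$, then $h_1,\dots,h_r,g$ freely generate a free group, by Lemma \ref{pingpong}. If $k\in E$, the group they generate contains $g_k\la Y^\ell,V^2\ra g_k^{-1}\simeq\Z^2$, so it is not free.

3. Take the same $g$, and $g'=g_k'V^2g_k'^{-1}$. If $k\notin E$, then $g'\notin\la H,g\ra$ by Lemma \ref{pingpong}. If $k\in E$, then $g_k'=hg_kY^n$ for some $h\in H$ and $n\in\Z$. Since $V$ commutes with $Y$, we get $g'=hgh^{-1}\in\la H,g\ra$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $-\chi(\Sigma)=r+m$ with $m\geq0$, so that $\pi_1(\Sigma)$ is free of rank $r+m+1$. Put $c=g_k\Lambda g_k^{-1}$. Let $\rho_k$ send a fixed basis of $\pi_1(\Sigma)$ to
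$$h_1,\dots,h_r,\qquad c^{m+1},\qquad c\,h_1c^{-1},\ \dots,\ c^mh_1c^{-m}.$$
This is a computable sequence of representations with values in $\SU(2,1;\Z[i,1/2])$.

Suppose that $k\notin E$. By Lemma \ref{pingpong}, the group $\la H,c\ra$ is discrete and equal to $H*\la c\ra$. The listed elements are part of a basis of the kernel of the map $H*\la c\ra\to\Z/(m+1)\Z$ that kills $H$ and sends $c$ to $1$. So $\rho_k$ is discrete and faithful.

Suppose that $k\in E$. Then $H$ contains $h=g_kY^\ell g_k^{-1}$. Since $V$ commutes with all Heisenberg translations,
$$c^{\,n}hc^{-n}=g_k\,[2^n\ell i,0]\,g_k^{-1}\qquad\text{for all }n\in\Z .$$
Letting $n\to-\infty$ through multiples of $m+1$, we obtain non-trivial elements of the image of $\rho_k$ that converge to the identity. So $\rho_k$ is not discrete. Taking $n=m+1$, we obtain the relation $c^{m+1}hc^{-(m+1)}=h^{2^{m+1}}$, in which $h$ is a non-trivial word in $h_1,\dots,h_r$. So $\rho_k$ is not faithful.

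Since $E$ is undecidable, the theorem is proved.
\end{proof}

\section{Remarks and comments}\label{remarks}

\subsection{Certificates of discreteness}

The set $E$ can be enumerated by an algorithm, since halting can be observed. Its complement therefore cannot. So there is not even a procedure that stops on all the discrete and faithful representations $\rho_k$, and only on those.

This applies to any method that proves discreteness by a finite, mechanically checkable certificate, such as a finite-sided fundamental polyhedron or a finite ping-pong configuration. Each sound method of this kind misses some discrete and faithful $\rho_k$. For the same reason, any sound and recursively axiomatised theory fails to prove the discreteness of some discrete and faithful $\rho_k$.

\subsection{Other groups and other surfaces}

Theorem \ref{main} carries over to every Lie group that contains SU(2,1) or PU(2,1) as a closed subgroup. Examples are PU($n$,1) for $n\geq2$, and ${\rm SL}(3,\C)$.

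The fundamental group of a closed surface of genus at least $r+1$ maps onto the free group of rank $r+1$. Discreteness of the image is therefore undecidable for representations of these groups too.

\subsection{What is left open}

Our argument does not treat the following cases.
\begin{itemize}
\item We have not estimated $r$, which depends on the size of Conway's list. In particular, we say nothing about the 1-punctured torus or the 3-punctured sphere.
\item The representations $\rho_k$ are not claimed to be type-preserving. We do not know whether Theorem \ref{main} holds under this extra requirement.
\item For closed surfaces, we do not prove that being both discrete and faithful is undecidable.
\end{itemize}

\end{document}
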